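\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Uc}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\scal}[1]{\langle #1\rangle}
\DeclareMathOperator{\rea}{Re}
\DeclareMathOperator{\ima}{Im}
\DeclareMathOperator{\dive}{div}

\title[Scattering for mass-subcritical Hartree equations]{Large data scattering for the Schr\"odinger--Poisson and mass-subcritical Hartree equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the defocusing Hartree equation
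\[
i\partial_tu+\tfrac12\Delta u=(|x|^{-\gamma}*|u|^2)u,\quad (t,x)\in\R\times\R^N,
\]
with $N\ge3$, $\frac12<\gamma<2$ and $\gamma\le N-2$. This range is mass-subcritical and contains the three-dimensional Schr\"odinger--Poisson equation. We prove that every radial $L^2$-solution scatters, with a phase correction when $\gamma\le1$, and that the convergence holds in $H^1$ for $H^1$ data. Neither smallness nor spatial decay is assumed. The proof rests on a Morawetz estimate localized in momentum and on the decay of radial potentials. For the Schr\"odinger--Poisson equation we also prove modified scattering for all non-radial $H^1$ data of finite variance.
\end{abstract}

\maketitle

\section{Introduction}\label{S1}

This paper concerns the long time behavior of solutions to
\begin{equation}\label{H}
i\partial_tu+\tfrac12\Delta u=Vu,\qquad V=|x|^{-\gamma}*|u|^2,\qquad u(0)=u_0,
\end{equation}
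where $u:\R\times\R^N\to\mathbb C$ and $N\ge3$. For $N=3$ and $\gamma=1$ this is the repulsive Schr\"odinger--Poisson equation. The flow conserves
\begin{align*}
M&=\int|u(t,x)|^2dx,\tag{Mass}\\
E&=\frac12\int|\nabla u(t,x)|^2+V(t,x)|u(t,x)|^2dx.\tag{Energy}
\end{align*}
The scaling $\lambda^{(N+2-\gamma)/2}u(\lambda^2t,\lambda x)$ preserves the $\dot H^{\gamma/2-1}$-norm, so \eqref{H} is mass-subcritical for $\gamma<2$. The interaction is called short range if $\gamma>1$ and long range if $\gamma\le1$.

Scattering in the energy space was proved for $2<\gamma<\min\{4,N\}$ by Ginibre--Velo \cite{GV-energy} and Nakanishi \cite{Nak-energy}. Miao--Xu--Zhao \cite{MXZ} proved it in $L^2$ for $\gamma=2$ and radial data. Below $\gamma=2$, the results known to us require spatial decay of the data, typically
\[
u_0\in\Sigma:=\{f\in H^1:\ |x|f\in L^2\}.
\]
For $1<\gamma<2$, scattering of such solutions follows from the pseudo-conformal law; see Hayashi--Tsutsumi \cite{HT} and Hayashi--Ozawa \cite{HO}. For $\gamma\le1$, nonzero solutions are not asymptotically free \cite{HT}. In that case modified wave operators were constructed in \cite{GO,GV-long,Nak-long}. The asymptotics for the Cauchy problem were found for small weighted data by Hayashi--Naumkin \cite{HN,HN2}; see also Kato--Pusateri \cite{KP}. For large data there are decay estimates \cite{IZL,Castella}.

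Two questions are left by these works. Do solutions scatter when $\gamma<2$ and the data merely have finite mass or energy? Do large solutions have modified free asymptotics when $\gamma\le1$? Our first result answers both for radial data when
\begin{equation}\label{range}
N\ge3,\qquad \tfrac12<\gamma<2,\qquad \gamma\le N-2.
\end{equation}
We write $D=-i\nabla$ and $U(t)=e^{it\Delta/2}$, and we use the unitary Fourier transform.

\begin{theorem}\label{main}
Assume \eqref{range}. Let $u_0\in L^2$ be radial, let $u$ be the global solution to \eqref{H}, and set
\[
S(t,\xi):=\int_1^tV(s,s\xi)\,ds.
\]
Then there exists $u_+\in L^2$ such that
\begin{equation}\label{scat}
\lim_{t\to\infty}\|u(t)-U(t)e^{-iS(t,D)}u_+\|_{L^2}=0.
\end{equation}
Moreover, the following hold.
\begin{enumerate}
\item If $\gamma>1$, then $U(-t)u(t)$ converges in $L^2$ as $t\to\infty$.
\item If $\gamma\le1$, then $S(t,\xi)\big/\int_1^ts^{-\gamma}ds\to(|\cdot|^{-\gamma}*|\hat u_+|^2)(\xi)$ for every $\xi\ne0$.
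\item If $u_0\in H^1$, then the convergence in \eqref{scat} and in (1) holds in $H^1$.
\end{enumerate}
\end{theorem}

\begin{remark}
Negative times follow by time reversal. For $N\ge4$ the theorem covers the whole short range mass-subcritical interval $1<\gamma<2$. The sign in \eqref{H} is essential, since the focusing equation has radial standing waves of every mass.
\end{remark}

\begin{remark}
The condition $\gamma\le N-2$ makes the potential of a radial density radially decreasing. The condition $\gamma>\frac12$ is the usual one for a phase of Dollard type \cite{Dollard,DG}. We do not treat non-radial data without decay, and we obtain no rate of convergence.
\end{remark}

We combine a Morawetz estimate with radial decay, as does the scheme that Dinh \cite{Dinh} used for the fourth-order NLS, which goes back to Dodson--Murphy \cite{DM} and Tao \cite{Tao}. There, a localized Morawetz estimate and the radial Sobolev embedding show that mass leaves bounded sets, and a scattering criterion finishes the proof.

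For $\gamma<2$ this is not enough, because the nonlinearity is strongest at large scales. A cloud of radius $R$ at rest only acquires a speed of order $R^{-\gamma/2}$. In the usual Morawetz action this can be masked by fast waves of tiny mass arriving from infinity. We therefore localize the action in momentum, and we use Newton's theorem in place of the radial Sobolev embedding. The argument has three steps.

\noindent{\bf Step 1. Scattering criterion.} We show that \eqref{scat} holds provided
\begin{gather}
\lim_{\kappa\to0}\ \limsup_{t\to\infty}\|\one_{|D|\le\kappa}u(t)\|_{L^2}=0,\label{A}\\
\lim_{t\to\infty}\|\one_{|x|\ge\eps t}\,U(-t)u(t)\|_{L^2}=0\quad\text{for every }\eps>0.\label{B}
\end{gather}

\noindent{\bf Step 2. Localized Morawetz estimate.} Let $B$ be the Morawetz operator of the vector field $\scal x^{\gamma/2-1}x$. For $K$ large depending on $M$, we prove that the bounded quantity
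\[
\Mc(t)=\scal{\arctan(B/K)u(t),u(t)}
\]
is nondecreasing, although $V$ is rough and depends on time. This gives a space-time bound in terms of the mass alone.

\noindent{\bf Step 3. Scattering.} The space-time bound makes several related quantities almost monotone. From them we deduce that $\Mc(t)$ tends to its largest possible value $\frac\pi2M$, and then \eqref{A} and \eqref{B}.

Several ingredients have linear ancestors. Positive commutators for repulsive potentials are due to Lavine \cite{Lavine}, and commutators $i[f(y),g(p)]$ were studied by Kato \cite{Kato}. Bounded functions of a conjugate operator were used as propagation observables by Sigal--Soffer \cite{SS} and Derezi\'nski \cite{Der}, and for radial nonlinear equations by Liu--Soffer \cite{LS}. The momentum scale $|x|^{-\gamma/2}$ is that of low energy scattering theory \cite{Yafaev}. Step 1 adapts standard arguments from \cite[Chapter 3]{DG}.

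Our second result removes the symmetry in the Coulomb case, for data of finite variance. Its proof is a variant of the argument of Tsutsumi--Yajima \cite{TY}; we know no reference for the statement.

\begin{theorem}\label{second}
Let $N=3$, $\gamma=1$ and $u_0\in\Sigma$. Then there exists $u_+\in L^2$ such that, with $V_+:=|\cdot|^{-1}*|\hat u_+|^2$,
\[
\lim_{t\to\infty}\Big\|u(t)-(it)^{-3/2}e^{i\frac{|x|^2}{2t}-iV_+(x/t)\log t}\,\hat u_+(x/t)\Big\|_{L^2}=0.
\]
\end{theorem}

Section \ref{S2} contains the commutator estimates. Section \ref{S3} recalls the local theory and proves the scattering criterion. Theorems \ref{main} and \ref{second} are proved in Sections \ref{S4} and \ref{S5}. From now on $\|\cdot\|$ is the $L^2$-norm and $r=|x|$.

\section{Commutator estimates}\label{S2}

Let $p=-i\partial_y$ on $L^2(\R)$. For $K\ge20$ and $L\in\R$, define
\[
A_L:=\arctan\frac{p-L}K,\qquad R_L:=(K+i(p-L))^{-1}.
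\]
These are the conjugates of $A_0$ and $R_0$ by $e^{iLy}$. Since $\arctan(\xi/K)=\int_0^\infty e^{-Kz}\sin(z\xi)\frac{dz}z$, the operator $A_0$ has the principal value kernel $e^{-K|y-y'|}/(2i(y'-y))$.

We call a positive function $\omega$ a {\bf weight} if $|\omega'|\le2\omega$. Then $\omega(y)\le e^{2|y-y'|}\omega(y')$. By Young's inequality, $\omega A_L\omega^{-1}-A_L$ and $\omega R_L\omega^{-1}$ are bounded on $L^2$.

For a real, locally Lipschitz $f$, put $Q_f(\phi,\psi):=\scal{i[f,A_L]\phi,\psi}$. When $L=0$,
\begin{equation}\label{kernel}
Q_f(\phi,\psi)=\frac12\iint e^{-K|y-y'|}\zeta(y,y')\phi(y')\overline{\psi(y)}\,dy\,dy',\qquad
\zeta:=-\int_0^1f'(y'+s(y-y'))\,ds.
\end{equation}

\begin{lemma}\label{comm}
Let $\omega,\omega_1,\omega_2$ be weights, $g=R_L\phi$ and $h=R_L\psi$. The following hold with absolute constants.
\begin{enumerate}
\item If $|f'|\le\omega_1\omega_2$, then $|Q_f(\phi,\psi)|\lesssim\|\omega_1\phi\|\,\|\omega_2\psi\|$.
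\item If $|f'|+|f''|+|f'''|\le\omega_1\omega_2$ and $\omega_1\phi,\omega_2\psi\in L^2$, then
\[
\Big|Q_f(\phi,\psi)+K\int f'g\bar h\,dy\Big|\lesssim\|\omega_1g\|\,\|\omega_2h\|.
\]
\item If $L=0$, $0\le-f'\le\omega^2$ and $\omega\phi\in L^2$, then
\[
Q_f(\phi,\phi)\ge\frac1{6K}\int\Big(\inf_{[y,y+1/K]}|f'|\Big)|\phi(y)|^2dy-\frac CK\|\omega g'\|^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $L=0$. Write $z=y-y'$. In (1) we have $|\zeta|\le e^{2|z|}\omega_1(y')\omega_2(y)$, and Young's inequality applies.

In (2) the same bound holds for $\partial_y\zeta$, $\partial_{y'}\zeta$ and $\partial_y\partial_{y'}\zeta$. By density we may assume $g,h\in C_0^\infty$. Insert $\phi=Kg+g'$ and $\psi=Kh+h'$ in \eqref{kernel} and integrate by parts. The kernel acting on $g(y')\overline{h(y)}$ is
\begin{multline*}
(K-\partial_y)(K-\partial_{y'})\big[\tfrac12e^{-K|z|}\zeta\big]\\
=K\zeta\,\delta(z)-Ke^{-K|z|}\big(\one_{z>0}\partial_{y'}\zeta+\one_{z<0}\partial_y\zeta\big)+\tfrac12e^{-K|z|}\partial_y\partial_{y'}\zeta.
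\end{multline*}
The first term gives $-K\int f'g\bar h$. The others are bounded by Young's inequality.

In (3), $\zeta$ is symmetric and nonnegative, and
\[
Q_f(\phi,\phi)=\frac12\iint e^{-K|z|}\zeta\,|\phi(y)|^2-\frac14\iint e^{-K|z|}\zeta\,|\phi(y)-\phi(y')|^2.
\]
In the first integral we keep only $y\le y'\le y+1/K$. For the second, we use $\zeta\le e^{4|z|}\omega(y)^2$ and
\[
\phi(y)-\phi(y-z)=g'(y)-g'(y-z)+K\int_0^zg'(y-s)\,ds.
\]
It is therefore at most $\int e^{-(K-8)|z|}(2+K|z|)^2dz\,\|\omega g'\|^2\lesssim K^{-1}\|\omega g'\|^2$.
\end{proof}

On $\R^N$ we use the operator $J(t):=x+it\nabla=U(t)xU(-t)$.

\begin{lemma}\label{lip}
If $f$ is bounded and Lipschitz on $\R^N$ and $t>0$, then
\[
\|(f(x)-f(tD))\psi\|\lesssim\|\nabla f\|_{L^\infty}\big(\|J(t)\psi\|+\sqrt t\,\|\psi\|\big).
\]
\end{lemma}

\begin{proof}
Mollifying $f$ at scale $\sqrt t$ changes it by $O(\sqrt t\|\nabla f\|_{L^\infty})$. So we may assume that $f$ is smooth and $\|\Delta f\|_{L^\infty}\lesssim t^{-1/2}\|\nabla f\|_{L^\infty}$. We have $U(-t)f(x)U(t)=f(x+tD)$. The operators $f(\tau x+tD)=e^{-i\tau|x|^2/2t}f(tD)e^{i\tau|x|^2/2t}$ satisfy
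\[
\partial_\tau f(\tau x+tD)=(\nabla f)(\tau x+tD)\cdot x+\tfrac{it}2(\Delta f)(\tau x+tD).
\]
Apply this to $U(-t)\psi$ and integrate over $0\le\tau\le1$.
\end{proof}

\section{Local theory}\label{S3}

We recall the well-posedness theory from \cite{GV80} and \cite[Chapters 4 and 6]{Cazenave}.

\begin{proposition}\label{wp}
Let $N\ge3$ and $0<\gamma<2$. For $u_0\in L^2$, \eqref{H} has a unique solution
\[
u\in C(\R,L^2)\cap L^{8/\gamma}_{\rm loc}(\R,L^{4N/(2N-\gamma)}).
\]
The mass is conserved, and $u_0\mapsto u$ is continuous from $L^2$ to $C([-T,T],L^2)$ for every $T$. If $u_0\in H^1$, then $u\in C(\R,H^1)$ and the energy is conserved. If $u_0\in\Sigma$, then $u\in C(\R,\Sigma)\cap C^1(\R,\Sigma^*)$.
\end{proposition}

Until the end of Section \ref{S4} we assume \eqref{range}, and $u\ne0$ is a radial solution. Define
\[
m(t,r):=\int_{|x'|\le r}|u(t,x')|^2dx',\qquad F(t,r):=\int\frac{|u(t,x')|^2}{\max\{r,|x'|\}^{1+\gamma}}\,dx'.
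\]
Note that $F$ is nonincreasing in $r$, $r^{1+\gamma}F$ is nondecreasing, and $m\le r^{1+\gamma}F\le M$.

\begin{lemma}[Radial potentials]\label{newton}
We have $V(t,r)=\int\Gamma(r,|x'|)|u(t,x')|^2dx'$, where $\Gamma$ is symmetric, homogeneous of degree $-\gamma$, and
\begin{equation}\label{Gamma}
0\le\Gamma(r,r')\lesssim\max\{r,r'\}^{-\gamma},\qquad
\one_{r'<r}\,r^{-1-\gamma}\lesssim-\partial_r\Gamma(r,r')\lesssim\max\{r,r'\}^{-1-\gamma}.
\end{equation}
In particular,
\begin{equation}\label{force}
0\le V\lesssim Mr^{-\gamma},\qquad m\,r^{-1-\gamma}\lesssim-\partial_rV\lesssim F\le Mr^{-1-\gamma}.
\end{equation}
\end{lemma}

\begin{proof}
Here $\Gamma(r,|x'|)$ is the mean of $|x-x'|^{-\gamma}$ over $|x|=r$. If $\gamma=N-2$, Newton's theorem gives $\Gamma=\max\{r,r'\}^{-\gamma}$.

Let $\gamma<N-2$. For $0<s<N-1$, the spherical mean of $|x-x'|^{-s}$ is $O(\max\{r,|x'|\}^{-s})$. The cases $s=\gamma$ and $s=1+\gamma$ give the upper bounds. By the divergence theorem,
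\[
-\partial_r\Gamma(r,|x'|)=\frac{\gamma(N-2-\gamma)}{|\mathbb S^{N-1}|\,r^{N-1}}\int_{|x|\le r}|x-x'|^{-2-\gamma}dx,
\]
which gives the lower bound.
\end{proof}

\begin{lemma}[Scattering criterion]\label{crit}
Assume \eqref{A} and \eqref{B}. Then $e^{iS(t,D)}U(-t)u(t)$ converges in $L^2$ as $t\to\infty$. Moreover, for every bounded Lipschitz $f$,
\begin{equation}\label{xp}
\lim_{t\to\infty}\|(f(x/t)-f(D))u(t)\|=0.
\end{equation}
\end{lemma}

\begin{proof}
Constants may depend on $M$. Apply Lemma \ref{lip} to $f(\cdot/t)$ and $U(t)\one_{|x|\le\eps t}U(-t)u(t)$. By \eqref{B}, the upper limit in \eqref{xp} is $O(\eps)$ for every $\eps>0$. This proves \eqref{xp}.

Fix $\eta\in(0,1)$. By \eqref{A}, choose $\kappa>0$ with $\limsup\|\one_{|D|\le2\kappa}u(t)\|<\eta$. Let $0\le\chi\le1$ be smooth, equal to $0$ for $|x|\le\kappa$ and to $1$ for $|x|\ge2\kappa$. Write $\chi_t=\chi(x/t)$. By \eqref{xp}, $\|(1-\chi_t)u(t)\|\le\eta$ for large $t$. Set
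\[
\tilde V(t,x):=V(t,\max\{|x|,\kappa t\}),\qquad\tilde S(t,\xi):=\int_1^t\tilde V(s,s\xi)\,ds.
\]
Then $\tilde V$ is bounded, $\|\nabla\tilde V(t)\|_{L^\infty}\le C_\kappa t^{-1-\gamma}$, $\chi_t\tilde V=\chi_tV$, and $\tilde S=S$ for $|\xi|\ge\kappa$.

Let $\eps>0$ be small and then $T\ge1$ large. By \eqref{B}, there is $\varphi\in C_0^\infty(|x|\le\eps T)$ with $\|\varphi\|^2\le M$ and $\|U(T)\varphi-u(T)\|\le\eta$. Let $\psi\in C([T,\infty),\Sigma)$ solve
\[
i\partial_t\psi+\tfrac12\Delta\psi=\tilde V\psi,\qquad\psi(T)=U(T)\varphi.
\]
The function $J\psi$ solves the same equation with the source $it(\nabla\tilde V)\psi$. As $\gamma>\frac12$,
\begin{equation}\label{Jpsi}
\|J(t)\psi(t)\|\lesssim\eps T+C_\kappa\sqrt t,\qquad t\ge T.
\end{equation}
By Lemma \ref{lip} and \eqref{Jpsi},
\[
\big\|\partial_t\big(e^{i\tilde S(t,D)}U(-t)\psi\big)\big\|=\|(\tilde V(t,x)-\tilde V(t,tD))\psi\|\le C_\kappa t^{-1-\gamma}(\eps T+\sqrt t).
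\]
This is integrable, so $e^{i\tilde S(t,D)}U(-t)\psi(t)$ converges in $L^2$.

Next we compare $u$ with $\psi$. We have
\[
(i\partial_t+\tfrac12\Delta-\tilde V)(\chi_tu)=-it^{-2}(\nabla\chi)(x/t)\cdot Ju+\tfrac12t^{-2}(\Delta\chi)(x/t)u,
\]
and the right side lies in $H^{-1}$. Pairing with $\psi$ and moving $J$ onto $\psi$ gives
\[
\Big|\frac d{dt}\scal{\chi_tu,\psi}\Big|\le C_\kappa t^{-2}(\|J\psi\|+1).
\]
By \eqref{Jpsi}, the integral over $[T,\infty)$ is at most $C_\kappa(\eps+T^{-1/2})$, which we make smaller than $\eta$. Hence $\rea\scal{\chi_tu(t),\psi(t)}\ge M-C\eta$, and so $\|u(t)-\psi(t)\|\lesssim\sqrt\eta$ for all $t\ge T$.

Thus, for large $t$, the function $e^{iS(t,D)}U(-t)u(t)$ is within $C\sqrt\eta$ of the convergent family $\one_{|D|>\kappa}e^{i\tilde S(t,D)}U(-t)\psi(t)$. Since $\eta$ is arbitrary, it is Cauchy.
\end{proof}

\section{Scattering for radial data}\label{S4}

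\subsection{Change of variables}
For $0\le\kappa\le1$, define
\[
c=c_\kappa(r):=r^{-2}\scal r^{2-\gamma}+\kappa^2,\qquad b=b_\kappa:=c^{-1/2},\qquad y:=\int_1^r\frac{ds}{b(s)}.
\]
Then $r\mapsto y$ maps $(0,\infty)$ onto $\R$, and
\begin{equation}\label{b}
b_0=r\scal r^{\gamma/2-1}\le\min\{r,r^{\gamma/2}\},\qquad b\le\min\{b_0,\kappa^{-1}\},\qquad\frac\gamma2\le\frac{r\partial_rb_0}{b_0}\le1.
\end{equation}
The map
\[
(\Uc_\kappa u)(y):=|\mathbb S^{N-1}|^{1/2}\,b^{1/2}r^{(N-1)/2}u(r)
\]
is unitary from $L^2_{\rm rad}(\R^N)$ onto $L^2(\R)$. It turns the Morawetz operator
\[
B_\kappa:=-i\Big(b\,\partial_r+\tfrac12\partial_rb+\tfrac{N-1}{2r}b\Big)
\]
into $p$. A direct computation shows that it turns $-\frac12\Delta$ into
\[
\tfrac12pcp+q,\qquad q:=\frac{\partial_r^2b}{4b}-\frac{3(\partial_rb)^2}{8b^2}+\frac{(N-1)(N-3)}{8r^2}.
\]

We have $\partial_y=(b/r)\,r\partial_r$ with $b/r\le1$, and $|(r\partial_r)^jb|\lesssim b$ uniformly in $\kappa$. Put $\sigma:=bc_0/r$. For $1\le j\le3$ it follows that, uniformly in $\kappa$,
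\begin{equation}\label{symb}
|\partial_y^jc|\lesssim\sigma\lesssim-\partial_yc,\quad|\partial_y^jq|\lesssim br^{-3},\quad|\partial_y^j(r/b)|\lesssim1,\quad|\partial_y^jr^2|\lesssim rb=\tfrac12\partial_yr^2.
\end{equation}
The square roots of $c$, $\sigma^{\pm1}$, $r^{\pm2}$, $rb$, $br^{-3}$ and $bF$ are weights in the variable $y$. By Lemma \ref{comm}(2), if $K$ is large depending on $N$ and $\gamma$, then for all $L$ and $\kappa$,
\begin{equation}\label{pos}
Q_c(p\psi,p\psi)\gtrsim K\int\sigma|g'|^2dy,\qquad-Q_{r^2}(\psi,\psi)\ge K\int rb|g|^2dy,\qquad g=R_L\psi.
\end{equation}
Finally, set
\[
\varpi:=b_0r^{-3},\qquad\Dc(t):=\int(\varpi+b_0F)|u(t,x)|^2dx.
\]
Lemma \ref{comm}(1), together with \eqref{force} and \eqref{symb}, gives for all $L$ and $\kappa$
\begin{equation}\label{err}
|Q_{q+V}(\psi,\psi)|\lesssim\Dc(t)\qquad\text{whenever }|\psi|=|\Uc_\kappa u(t)|.
\end{equation}

\begin{remark}\label{reg}
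We derive the differential inequalities of the next two subsections for $u_0\in\Sigma$. By Hardy's inequality, the squared $\Sigma$-norm of a radial $u$ is comparable to $\int c|\phi'|^2+(r^{-2}+r^2)|\phi|^2dy$, where $\phi=\Uc_\kappa u$. The operator $A_L$ is bounded for this norm, so the computations are justified by Proposition \ref{wp}.

Their integrated forms involve only bounded quadratic forms on $L^2$ and, on the smaller side, nonnegative integrals. They extend to all radial $u_0\in L^2$ by approximation with data of the same mass, Proposition \ref{wp} and Fatou's lemma.
\end{remark}

\subsection{Morawetz estimate}
Define
\[
\Mc_\kappa(t):=\scal{A_0\,\Uc_\kappa u(t),\Uc_\kappa u(t)},\qquad\Mc:=\Mc_0.
\]
Clearly $|\Mc_\kappa|\le\frac\pi2M$. With $\phi=\Uc_\kappa u$ and $L=0$,
\begin{equation}\label{dM}
\frac d{dt}\Mc_\kappa=\tfrac12Q_c(p\phi,p\phi)+Q_q(\phi,\phi)+Q_V(\phi,\phi).
\end{equation}

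\begin{proposition}\label{mora}
If $K$ is large depending on $N,\gamma,M$, then for all $t_1<t_2$,
\[
\int_{t_1}^{t_2}\Dc(t)\,dt\le C(N,\gamma,M)\big(\Mc(t_2)-\Mc(t_1)\big).
\]
\end{proposition}

\begin{proof}
Here $\kappa=0$, so $b=b_0$ and $\sigma=1/(rb)$. In this proof the implicit constants depend only on $N$ and $\gamma$. Let $g=R_0\phi$ and
\[
X:=\int\sigma|g'|^2+\varpi|g|^2\,dy.
\]

\noindent{\bf The linear part.} By Lemma \ref{comm}(2) and \eqref{symb},
\begin{equation}\label{lin}
\tfrac12Q_c(p\phi,p\phi)+Q_q(\phi,\phi)=KP+O(X),\qquad P:=\int-\tfrac12(\partial_yc)|g'|^2-(\partial_yq)|g|^2dy.
\end{equation}
We claim that $P\gtrsim X$. Since $\varpi\le\sigma$, by density it suffices to take $g\in C_0^\infty(\R)$. Let $v=\Uc_0^{-1}g$, $\beta=1+\frac\gamma2$ and $a=\scal x^\beta/\beta$, so that $\partial_ra=b$. The classical Morawetz identity gives
\[
P=\scal{i[-\tfrac12\Delta,B_0]v,v}=\int(\partial_rb)|\partial_rv|^2-\tfrac14(\Delta^2a)|v|^2dx.
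\]
Since $N+\beta>4$ and $\beta<2$,
\begin{multline*}
\frac{-\Delta^2a}{2-\beta}=(N+\beta-2)(N+\beta-4)\scal x^{\beta-4}\\
+2(4-\beta)(N+\beta-4)\scal x^{\beta-6}+(4-\beta)(6-\beta)\scal x^{\beta-8}\ge0.
\end{multline*}
By \eqref{b}, it follows that $P\gtrsim\int r^2\varpi|\partial_rv|^2dx$. Also $\dive(\varpi x)\ge(N-3+\frac\gamma2)\varpi$. Integration by parts and the Cauchy--Schwarz inequality then give
\[
\int\varpi|v|^2dx\lesssim\int r^2\varpi|\partial_rv|^2dx.
\]
Finally, $\sigma|B_0v|^2\lesssim r^2\varpi|\partial_rv|^2+\varpi|v|^2$. This proves the claim.

\noindent{\bf The nonlinear part.} Put $w:=br^{-1-\gamma}$, a decreasing function of $r$. By \eqref{b}, $w\le\sigma$. Hence \eqref{force} gives
\[
mw\lesssim-\partial_yV\lesssim M\sigma.
\]
The function $m$ is nondecreasing in $y$, and $|\partial_y\log w|\le3$. Thus Lemma \ref{comm}(3) yields
\begin{equation}\label{nonlin}
Q_V(\phi,\phi)\ge\frac1{CK}\int mw|u|^2dx-\frac{CM}KX.
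\end{equation}
Since $b$ is increasing, symmetry in $x$ and $x'$ gives
\[
\int bF|u|^2dx\le\iint w(\max\{|x|,|x'|\})|u(x)|^2|u(x')|^2dx\,dx'=2\int mw|u|^2dx.
\]

We now insert \eqref{lin} and \eqref{nonlin} in \eqref{dM}. For $K$ large depending on $M$, the term $KP$ absorbs the errors, and
\[
\frac d{dt}\Mc\gtrsim KX+\frac1K\int bF|u|^2dx.
\]
It remains to note that $\phi=Kg+g'$ and $\varpi\le\sigma$, so that $\int\varpi|u|^2dx\le2K^2X$.
\end{proof}

We fix such a $K$, for which \eqref{pos} also holds. From now on constants may depend on $M$. The function $\Mc$ is nondecreasing and bounded, so
\[
\int_\R\Dc\,dt<\infty,\qquad\delta(T):=\Mc(\infty)-\Mc(T)\to0\quad\text{as }T\to\infty.
\]

\begin{proposition}\label{sat}
We have $\Mc(\infty)=\frac\pi2M$.
\end{proposition}

\begin{proof}
Again $\kappa=0$ and $\phi=\Uc_0u$. For a small $\theta\in(0,\frac12)$ and $t\ge1$, set
\[
\psi:=e^{-i\theta r^2/2t}\phi,\qquad\Gc_L(t):=\scal{A_L\psi,\psi}.
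\]
By \eqref{pos}, the derivative of $s\mapsto\scal{A_0e^{-isr^2}\phi,e^{-isr^2}\phi}$ is nonpositive. Hence
\begin{equation}\label{GM}
\Gc_0(t)\le\Mc(t).
\end{equation}
The function $\psi$ solves
\[
i\partial_t\psi=\Big[\tfrac12pcp+\frac\theta{2t}\Big(p\frac rb+\frac rbp\Big)-\frac{\theta(1-\theta)}{2t^2}r^2+q+V\Big]\psi.
\]
Therefore
\[
\frac d{dt}\Gc_L=\tfrac12Q_c(p\psi,p\psi)+\frac\theta t\rea Q_{r/b}(p\psi,\psi)-\frac{\theta(1-\theta)}{2t^2}Q_{r^2}(\psi,\psi)+Q_{q+V}(\psi,\psi).
\]
With $g_L=R_L\psi$, put $Y_L:=\int\sigma|g_L'|^2dy$ and $Z_L:=t^{-2}\int rb|g_L|^2dy$. Lemma \ref{comm}(2) with $\omega_1=\sigma^{1/2}$ and $\omega_2=\sigma^{-1/2}=(rb)^{1/2}$ bounds the second term by $C\theta K\sqrt{Y_LZ_L}$. By \eqref{pos} and \eqref{err},
\[
\frac d{dt}\Gc_L\ge K\Big(\frac{Y_L}C-C\theta\sqrt{Y_LZ_L}+\frac\theta4Z_L\Big)-C\Dc\ge\frac{\theta K}8Z_L-C\Dc,
\]
provided $\theta$ is small, independently of $L$. By Proposition \ref{mora}, for $t\ge T\ge1$,
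\begin{equation}\label{GL}
\frac{\theta K}8\int_T^tZ_L\,ds\le\Gc_L(t)-\Gc_L(T)+C\delta(T).
\end{equation}
In particular $\Dc+Z_0$ is integrable on $[1,\infty)$. So there are $t_n\to\infty$ with $t_n(\Dc+Z_0)(t_n)\to0$.

Define $r_n\ge1$ by $r_nb(r_n)=t_n$. Then $w(r_n)=b(r_n)^2r_n^{-\gamma}/t_n\gtrsim1/t_n$. At time $t_n$ we have
\[
\Dc\ge\int_{|x|\le r_n}mw|u|^2dx\ge\tfrac12w(r_n)m(t_n,r_n)^2.
\]
Hence $\|\one_{r\le r_n}\psi(t_n)\|\to0$. Also $\|\one_{r\ge r_n}g_0(t_n)\|^2\le t_nZ_0(t_n)\to0$. Since $K\|g_0\|^2=\rea\scal{\psi,g_0}$, splitting this integral at $r_n$ gives $\|g_0(t_n)\|\to0$. In terms of the Fourier transform in $y$,
\begin{equation}\label{escape}
\int_I|\hat\psi(t_n,\xi)|^2d\xi\to0\qquad\text{for every bounded interval }I.
\end{equation}

It remains to exclude escape to $\xi=-\infty$. Fix $\eta>0$ and $T\ge1$. Since $A_L\to\frac\pi2$ strongly as $L\to-\infty$, there is $L$ with $\Gc_L(T)\ge\frac\pi2M-\eta$. By \eqref{GL}, for $t\ge T$,
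\[
\frac\pi2\int_{\xi\le L}|\hat\psi(t,\xi)|^2d\xi\le\frac\pi2M-\Gc_L(t)\le\eta+C\delta(T).
\]
Together with \eqref{escape}, this gives $\liminf\Gc_0(t_n)\ge\frac\pi2M-2\eta-2C\delta(T)$. We use \eqref{GM}, and let $\eta\to0$ and $T\to\infty$.
\end{proof}

\subsection{Scattering}
We now verify the two hypotheses of Lemma \ref{crit}.

\begin{proposition}\label{pA}
Every radial $L^2$-solution satisfies \eqref{A}.
\end{proposition}

\begin{proof}
By \eqref{dM}, \eqref{pos} and \eqref{err}, $\frac d{dt}\Mc_\kappa\ge-C\Dc$ uniformly in $\kappa$. Hence
\[
\Mc_\kappa(t)\ge\Mc_\kappa(T)-C\delta(T),\qquad t\ge T.
\]
As $\kappa\to0$, $\Uc_\kappa\to\Uc_0$ strongly; this is clear on radial functions in $C_0^\infty(\R^N\setminus\{0\})$. So $\Mc_\kappa(T)\to\Mc(T)$. Proposition \ref{sat} now gives
\begin{equation}\label{Mk}
\lim_{\kappa\to0}\ \limsup_{t\to\infty}\Big(\frac\pi2M-\Mc_\kappa(t)\Big)=0.
\end{equation}
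Since $(1+s^2)^{-1}\le\frac\pi2-\arctan s$ on $\R$,
\[
K^2\|(K+iB_\kappa)^{-1}u(t)\|^2\le\tfrac\pi2M-\Mc_\kappa(t).
\]
Let $f=\one_{|D|\le\kappa}u(t)$. From $b_\kappa\le\kappa^{-1}$ and Hardy's inequality, $\|B_\kappa f\|\lesssim\kappa^{-1}\|\nabla f\|\le\|f\|$. Therefore
\[
\|f\|^2=\scal{(K+iB_\kappa)^{-1}u(t),(K-iB_\kappa)f}\lesssim\big(\tfrac\pi2M-\Mc_\kappa(t)\big)^{1/2}\|f\|,
\]
and \eqref{A} follows from \eqref{Mk}.
\end{proof}

Let $G_s$ denote the convolution kernel of $e^{s^2\Delta}$.

\begin{proposition}\label{pB}
Every radial $L^2$-solution satisfies \eqref{B}.
\end{proposition}

\begin{proof}
For $\eps,\ell_0>0$ and $t\ge1$, put $\ell=\ell_0+\eps t$ and
\[
\Phi(t):=\int e^{-|x|^2/\ell^2}|U(-t)u(t)|^2dx.
\]
Since $J=-e^{i|x|^2/2t}\,tD\,e^{-i|x|^2/2t}$, the kernel of $e^{-|J|^2/\ell^2}$ has modulus $G_s(x-x')$, where $s=t/\ell\le1/\eps$. As $\ell$ is increasing,
\[
\frac d{dt}\Phi\ge-2\iint_{|x|\le|x'|}G_s(x-x')|V(x)-V(x')|\,|u(x)|\,|u(x')|\,dx\,dx'.
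\]

In the region $1\le|x|\le|x'|$, \eqref{force} gives
\[
|V(x)-V(x')|\lesssim|x-x'|F(|x|)\lesssim\scal{x-x'}^4F(|x'|).
\]
Its contribution is thus at most $C_\eps\int_{|x|\ge1}F|u|^2dx\le C_\eps\Dc$.

In the region $|x|\le\min\{1,|x'|\}$ we have $|V(x)-V(x')|\le V(x)\lesssim\varpi(x)$. Now $\varpi\sim\min\{r^{-2},r^{-3+\gamma/2}\}$, and $G_s*r^{-\nu}\lesssim r^{-\nu}$ uniformly in $s$ for $0<\nu<N$. So $G_s*\varpi\lesssim\varpi$. By the Cauchy--Schwarz inequality, this region contributes at most
\[
C\Big(\int\varpi|u|^2\Big)^{1/2}\Big(\int(G_s*\varpi)|u|^2\Big)^{1/2}\lesssim\Dc.
\]

Hence $\Phi(t)\ge\Phi(T)-C_\eps\delta(T)$ for $t\ge T$, with $C_\eps$ independent of $\ell_0$. Given $\eta>0$, choose $T$ with $C_\eps\delta(T)\le\eta$, and then $\ell_0$ with $\Phi(T)\ge M-\eta$. For large $t$ we have $\ell\le2\eps t$, so
\[
(1-e^{-1})\|\one_{|x|\ge2\eps t}U(-t)u(t)\|^2\le M-\Phi(t)\le2\eta.\qedhere
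\]
\end{proof}

\noindent{\it Proof of Theorem \ref{main} in $L^2$.}
Lemma \ref{crit} and Propositions \ref{pA} and \ref{pB} give \eqref{scat}. If $\gamma>1$, then $S(t,\xi)$ converges for each $\xi\ne0$ by \eqref{force}. So (1) follows by dominated convergence.

For (2), fix $\xi\ne0$. The function $f(x)=\Gamma(|\xi|,|x|)$ is bounded and Lipschitz by \eqref{Gamma}. By homogeneity, \eqref{xp} and \eqref{scat},
\[
t^\gamma V(t,t\xi)=\scal{f(x/t)u(t),u(t)}\to\int f|\hat u_+|^2=(|\cdot|^{-\gamma}*|\hat u_+|^2)(\xi).
\]
Integrating in time gives (2). \hfill$\Box$

\subsection{Energy scattering}
It remains to show that no energy escapes to high frequencies.

\noindent{\it Proof of Theorem \ref{main}(3).}
Let $u_0\in H^1$; constants now depend on $E$ as well. The function $e^{iS(t,D)}U(-t)u(t)$ is bounded in $H^1$, so it converges weakly to $u_+$ in $H^1$. It suffices to prove
\begin{equation}\label{goal}
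\limsup_{T\to\infty}\|\nabla u(T)\|\le\|\nabla u_+\|.
\end{equation}

Let $h(r)=\int_0^r\scal s^{-1-\gamma}ds$, which is bounded. The classical Morawetz identity reads
\[
\frac d{dt}\int h\ima(\bar u\,\partial_ru)\,dx=\int\scal x^{-1-\gamma}|\nabla u|^2-\frac14\Delta\dive\Big(h\frac xr\Big)|u|^2-h(\partial_rV)|u|^2dx.
\]
The last term is nonnegative, and $|\Delta\dive(hx/r)|\lesssim\scal x^{-3}\lesssim\varpi$. By Proposition \ref{mora}, the function
\[
\Dc_1(t):=\int\scal x^{-1-\gamma}|\nabla u|^2dx
\]
is therefore integrable in time.

By Hardy's inequality, $F\lesssim r^{-\mu}$ with $\mu=\max\{\gamma-1,0\}<1$. So \eqref{force} gives $|V(x)-V(x')|\lesssim|x-x'|\,|x'|^{-\mu}$. We use this bound if $|x'|\le1$ or $|x|\le|x'|/2$. Otherwise we use $|V(x)-V(x')|\lesssim|x-x'|F(|x'|)$. In all cases,
\[
|V(x)-V(x')|\lesssim|x-x'|\scal{x-x'}^3\Lambda(x'),\qquad\Lambda:=\one_{r\ge1}F+r^{-1}\scal r^{-2}.
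\]
Note that $\scal r^{1+\gamma}\Lambda^2\lesssim\varpi+b_0F$.

For $0<s\le1$, the functions $|z|\scal z^5|\nabla G_s(z)|$ and $\scal z^2G_s(z)$ are bounded in $L^1$. Since $V$ is real, Young's inequality gives, uniformly in $s$,
\begin{align*}
\Big|\frac d{dt}\|\nabla G_s*u\|^2\Big|&=2\big|\ima\scal{\nabla G_s*(Vu)-V\,\nabla G_s*u,\ G_s*\nabla u}\big|\\
&\lesssim\|\scal x^{\frac{1+\gamma}2}\Lambda u\|\,\|\scal x^{-\frac{1+\gamma}2}\nabla u\|\lesssim\Dc+\Dc_1.
\end{align*}
By \eqref{scat}, $\|\nabla G_s*u(t)\|\to\|\nabla G_s*u_+\|\le\|\nabla u_+\|$ as $t\to\infty$. We integrate over $[T,\infty)$ and then let $s\to0$:
\[
\|\nabla u(T)\|^2\le\|\nabla u_+\|^2+C\int_T^\infty(\Dc+\Dc_1)\,dt.
\]
This proves \eqref{goal}. The $H^1$ version of (1) follows by dominated convergence. \hfill$\Box$

\section{Scattering for non-radial data of finite variance}\label{S5}

\noindent{\it Proof of Theorem \ref{second}.}
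Constants depend on $u_0$. Define $v\in C((0,1],\Sigma)$ by
\[
u(t,x)=(it)^{-3/2}e^{i|x|^2/2t}\,\overline{v(1/t,x/t)}.
\]
Then $i\partial_sv+\frac12\Delta v=s^{-1}Wv$, where $W=|x|^{-1}*|v|^2$. The pseudo-conformal law \cite{GV80} takes the form
\[
\frac d{ds}\Big(s\|\nabla v\|^2+\int W|v|^2\Big)=\|\nabla v\|^2.
\]
Since $-\Delta W=4\pi|v|^2$, we have $\|\nabla W\|^2=4\pi\int W|v|^2$. We also have $4\pi\|v\|_{L^3}^3=\int\nabla W\cdot\nabla|v|$, as in Lions \cite{Lions}. Hence, for $0<s\le1$,
\begin{equation}\label{pc}
\|\nabla v(s)\|+\|v(s)\|_{L^3}^3\lesssim s^{-1/2},\qquad\|\nabla W(s)\|\lesssim1,\qquad\int_0^1\|\nabla v\|^2ds<\infty.
\end{equation}

Put $\Theta(s)=\int_s^1W(\tau)\frac{d\tau}\tau$ and $z=e^{-i\Theta}v$, so that $i\partial_sz=-\frac12e^{-i\Theta}\Delta v$. We show that $z(s)$ converges in $L^2$ as $s\to0$. For $s_0\in(0,1)$ and $\lambda\ge1$, let
\[
\varphi:=v(s_0)\min\big\{1,\lambda s_0^{-1/2}/|v(s_0)|\big\}.
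\]
By \eqref{pc},
\[
\|\varphi\|_{L^\infty}\le\lambda s_0^{-1/2},\qquad\|\nabla\varphi\|\lesssim s_0^{-1/2},\qquad\|v(s_0)-\varphi\|^2\le\lambda^{-1}s_0^{1/2}\|v(s_0)\|_{L^3}^3\lesssim\lambda^{-1}.
\]
For $\tau<s_0$ we also have $\|\nabla(\Theta(\tau)-\Theta(s_0))\|\lesssim\log(s_0/\tau)$. Therefore, for $s<s_0$,
\begin{align*}
|\scal{z(s_0)-z(s),e^{-i\Theta(s_0)}\varphi}|&\le\int_s^{s_0}\|\nabla v(\tau)\|\,\big\|\nabla\big(e^{i(\Theta(\tau)-\Theta(s_0))}\varphi\big)\big\|\,d\tau\\
&\lesssim\lambda s_0^{-1/2}\int_0^{s_0}\|\nabla v(\tau)\|\Big(1+\log\frac{s_0}\tau\Big)d\tau\lesssim\lambda\Big(\int_0^{s_0}\|\nabla v\|^2d\tau\Big)^{1/2}.
\end{align*}
By conservation of mass,
\[
\|z(s_0)-z(s)\|^2=2\rea\scal{z(s_0)-z(s),z(s_0)}\lesssim\lambda\Big(\int_0^{s_0}\|\nabla v\|^2d\tau\Big)^{1/2}+\lambda^{-1/2}.
\]
Taking $\lambda$ large and then $s_0$ small, we see that $z(s)$ has a limit $z_0$ in $L^2$.

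It remains to identify the phase. We have $W(s)\to W_0:=|x|^{-1}*|z_0|^2$ in $L^2+L^\infty$. Moreover $\partial_sW=-|x|^{-1}*\dive\ima(\bar v\nabla v)$. By the Hardy--Littlewood--Sobolev inequality and \eqref{pc},
\[
\|\partial_sW\|\lesssim\|v\|_{L^3}\|\nabla v\|\lesssim s^{-2/3}.
\]
So $\|W(s)-W_0\|\lesssim s^{1/3}$, and $\Theta(s)-W_0\log\frac1s$ converges almost everywhere to some real function $\Theta_0$. By dominated convergence,
\[
\big\|v(s)-e^{iW_0\log(1/s)}e^{i\Theta_0}z_0\big\|\to0\quad\text{as }s\to0.
\]
The theorem follows with $\hat u_+=e^{-i\Theta_0}\overline{z_0}$. \hfill$\Box$

\end{document}
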